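\documentclass[10pt]{amsart}
\usepackage{amsthm}
\usepackage{amssymb}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{problem}[theorem]{Problem}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Br}{\mathrm{Br}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\bc}{\mathbf{c}}
\newcommand{\bw}{\mathbf{w}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}

\title[Faithfulness of braid group actions]
{Faithfulness of braid group actions\\ on quantum groups
and cluster algebras:\\ finite type case}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

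\begin{abstract}
Lusztig's symmetries define an action of the braid group on the
quantized enveloping algebra of a simple Lie algebra.
We prove that this action is faithful in every finite type.
It is already faithful on the classical limit of De Concini, Kac, and Procesi.
The proof uses the signs of a tropical Y-system and the $0/\infty$ limit,
the tools with which Nakanishi proved the dilogarithm identities
of conformal field theories.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Braid group symmetries}

Let $\mathfrak{g}$ be a finite dimensional complex simple Lie algebra
with Cartan matrix $C=(C_{ij})_{i,j\in I}$, Weyl group $W$,
and Coxeter number $h$.
Let $\Br$ be its {\em braid group}, with generators $\sigma_i$ ($i\in I$).
Let $U_q(\mathfrak{g})$ be the quantized enveloping algebra over $\C(q)$,
with generators $E_i,F_i,K_i^{\pm1}$ and the conventions of \cite{Ja}.
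Lusztig \cite{L1} introduced the automorphisms $T_i$ given by
$T_i(K_\mu)=K_{s_i\mu}$ and
\begin{gather*}
T_i(E_i)=-F_iK_i,\qquad T_i(F_i)=-K_i^{-1}E_i,\\
T_i(E_j)=\sum_{r+s=-C_{ij}}(-1)^sq_i^{-s}E_i^{(r)}E_jE_i^{(s)},\quad
T_i(F_j)=\sum_{r+s=-C_{ij}}(-1)^sq_i^{s}F_i^{(s)}F_jF_i^{(r)},
\end{gather*}
where $j\neq i$.
They satisfy the braid relations, so that we have a homomorphism
\begin{align}
\label{eq:T}
\Br\longrightarrow \mathrm{Aut}\,U_q(\mathfrak{g}),
\qquad \beta\mapsto T_\beta .
\end{align}
The PBW bases and the product formula for the $R$-matrix are built from
this action, but they involve only lifts of elements of $W$.
The basic question about the whole group is the following one.

\begin{problem}
\label{prob:main}
Is the homomorphism \eqref{eq:T} injective?
\end{problem}

In type $A$ one can approach it through the Lawrence--Krammer representation
and Howe duality \cite{Kr,Bi,TL}, and we claim no novelty for that type.
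To our knowledge the problem has remained open in general,
in particular for $E_6$, $E_7$, and $E_8$.

\subsection{Classical limit and constant characters}

Let $\Delta\in\Br$ be the positive lift of the longest element $w_0\in W$,
and define $i^*$ by $w_0\alpha_i=-\alpha_{i^*}$.
Then $\Delta\sigma_i=\sigma_{i^*}\Delta$, and $\Delta^2$ is central.
By \cite[8.20]{Ja},
\begin{align}
\label{eq:TD}
T_\Delta(E_i)=-F_{i^*}K_{i^*},\quad
T_\Delta(F_i)=-K_{i^*}^{-1}E_{i^*},\quad
T_{\Delta^2}(E_i)=K_i^{-1}E_iK_i^{-1}.
\end{align}
Put $\bar E_i=(q_i-q_i^{-1})E_i$ and $\bar F_i=(q_i-q_i^{-1})F_i$.
Let $R$ be the local ring of $\C[q]$ at $q=1$.
Let $\cA$ be the smallest $\Br$-stable $R$-subalgebra of $U_q(\mathfrak{g})$
containing all $\bar E_i,\bar F_i,K_i^{\pm1}$.

\begin{theorem}[{\cite{DKP}, \cite[Section 12]{DP}}]
\label{thm:DKP}
The algebra $\cA_1=\cA/(q-1)\cA$ is commutative.
For any reduced word $(i_1,\dots,i_\nu)$ of $w_0$, it is the polynomial ring
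over $\C[K_i^{\pm1}\mid i\in I]$ in the $2\nu$ elements
$T_{i_1}\cdots T_{i_{k-1}}(\bar E_{i_k})$ and
$T_{i_1}\cdots T_{i_{k-1}}(\bar F_{i_k})$ $(1\le k\le\nu)$.
\end{theorem}

The group $\Br$ also acts on the quotient $\bar\cA=\cA_1/(K_i-1\mid i\in I)$.

Fix a bipartite decomposition $I=I_+\sqcup I_-$ of the Dynkin diagram, and set
\begin{align*}
\sigma_\pm=\prod_{i\in I_\pm}\sigma_i,\qquad
\kappa=\sigma_+\sigma_-,\qquad
P=\{(i,u)\in I\times\Z\mid i\in I_{(-1)^u}\}.
\end{align*}
Define $\gamma_u\in\Br$ ($u\in\Z$) by $\gamma_0=1$ and
$\gamma_{u+1}=\gamma_u\sigma_{(-1)^u}$.
An alternating product of $h$ factors $\sigma_\pm$ is a reduced expression
of $\Delta$ \cite[Ch.~V, \S6, Ex.~2]{Bou}. Hence
\begin{align}
\label{eq:belt}
\gamma_{u+2}=\kappa\gamma_u,\qquad
\gamma_{u+h}=\gamma_u\Delta,\qquad \kappa^h=\Delta^2,
\end{align}
and the map $(i,u)\mapsto(i^*,u+h)$ preserves $P$.

For $(i,u)\in P$, let $X_{i,u}$ be the image of
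$T_{\gamma_u}(\bar E_i)$ in $\bar\cA$.
By \eqref{eq:TD} and \eqref{eq:belt},
\begin{align*}
X_{i^*,u+h}=-T_{\gamma_u}(\bar F_i),\qquad
X_{i,u+2h}=X_{i,u},\qquad T_\kappa(X_{i,u})=X_{i,u+2}.
\end{align*}
Thus Theorem \ref{thm:DKP} says that $\bar\cA$ is freely generated by the
$X_{i,u}$ with $u$ taken modulo $2h$.
For $\xi\in\C^I$ we define the {\em constant character}
\begin{align*}
\chi_\xi:\bar\cA\rightarrow\C,\qquad \chi_\xi(X_{i,u})=\xi_i .
\end{align*}
It satisfies $\chi_\xi\circ T_\kappa=\chi_\xi$.

\subsection{Main result}

The following earlier results and methods are the closest to ours.

\begin{itemize}
\item[(i)] Krammer \cite{Kr} and Bigelow \cite{Bi} found a faithful linear
representation of $\Br$ in type $A$.
Cohen--Wales \cite{CW} and Digne \cite{Di} extended it to the other types.

\item[(ii)] Faithfulness of categorical actions was shown by
Khovanov--Seidel \cite{KS} in type $A$, by Brav--Thomas \cite{BT}
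in simply laced type, and by Jensen \cite{Je} in finite type.

\item[(iii)] Kashiwara--Kim--Oh--Park \cite{KKOP} proved faithfulness of the
action on the {\em bosonic extension}.
This algebra is made of a sequence of copies of $U_q^-(\mathfrak{g})$
indexed by $\Z$, whereas $U_q(\mathfrak{g})$ has only two.

\item[(iv)] De Concini--Kac--Procesi \cite{DKP} and Boalch \cite{Bo}
described the action on $\cA_1$ geometrically.
Goncharov--Shen \cite{GS} realized it on configurations of flags
by cluster transformations.

\item[(v)] Nakanishi \cite{N} proved the dilogarithm identities for pairs of
Dynkin diagrams. He showed that each tropical coefficient along the Y-system is
a positive or a negative monomial, and that the dilogarithm sum is constant.
He then computed the sum by giving all initial coefficients the
same value and letting it tend to $0$.
\end{itemize}

In \cite{BT,Je} the Garside normal form of a braid is read off from an
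unbounded grading, and the index in (iii) is a grading of the same kind.
In $U_q(\mathfrak{g})$ this index survives only modulo $2$.
We recover the lost information by the method of (v).
A braid which fixes the constant characters turns out to preserve
the specialization used there.
In the limit, the sign property excludes any cancellation among the exponents,
so a sum of exponents determines the whole monomial.

\begin{theorem}
\label{thm:main}
Let $\mathfrak{g}$ be of any finite type, and let $\beta\in\Br$.
If $\chi_\xi\circ T_\beta=\chi_\xi$ for all $\xi\in\C^I$,
then $\beta$ is a power of $\kappa$.
\end{theorem}

\begin{corollary}
\label{cor:main}
(i) The kernel of the action of $\Br$ on $\bar\cA$ is generated by $\Delta^2$.
\par
(ii) The actions of $\Br$ on $\cA_1$ and on $U_q(\mathfrak{g})$ are faithful.
Thus Problem \ref{prob:main} has an affirmative answer in every finite type.
\par
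(iii) Every $\beta\neq1$ acts nontrivially, through the quantum Weyl group,
on some finite dimensional simple $U_q(\mathfrak{g})$-module.
\end{corollary}

\begin{proof}
(i). An element of the kernel is some $\kappa^p$ by Theorem \ref{thm:main}.
It shifts the index $u$ of the free generators $X_{i,u}$ by $2p$,
so it acts trivially exactly when $h$ divides $p$.
(ii). An element acting trivially on $U_q(\mathfrak{g})$ or on $\cA_1$
is some $\Delta^{2n}$ by (i).
It sends $\bar E_i$ to $K_i^{-n}\bar E_iK_i^{-n}$, so $n=0$.
(iii). On finite dimensional modules of type 1 we have
$T_\beta(xv)=T_\beta(x)T_\beta(v)$.
These modules are semisimple, and they separate the elements of
$U_q(\mathfrak{g})$ \cite[5.11, 5.17]{Ja}. Now use (ii).
\end{proof}

\begin{remark}
The proof depends on the existence of $\Delta$, so it does not
cover Kac--Moody algebras of infinite type.
We also do not treat specializations of $q$ to algebraic numbers other than $1$.
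\end{remark}

Section 2 attaches Y-seeds to paths in the Cayley graph of $\Br$ and
states a counterpart of Theorem \ref{thm:main} for coefficients.
Section 3 deals with the tropical system, the central fact being
Proposition \ref{prop:linear}.
In Section 4 we pass from the quantum group to the coefficients and take
the $0/\infty$ limit.

\section{Reformulation by cluster algebras}

\subsection{Positive systems}

The Cayley graph of $\Br$ has an edge $(\gamma,i)$, of {\em color} $i$,
from $\gamma$ to $\gamma\sigma_i$.
Each translate of a braid relation bounds a {\em cell} with two sides,
and the resulting 2-complex is simply connected.
Paths always follow the direction of the edges.
Let $\Br^+$ be the positive monoid, and write $\gamma\le\gamma'$ if
$\gamma^{-1}\gamma'\in\Br^+$.
We use two standard facts \cite{BS}.
\begin{itemize}
\item[(G1)] For any $\gamma$, we have $\gamma_{-m}\le\gamma\le\gamma_m$
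for all large $m$.
\item[(G2)] Two paths with the same ends are related by {\em braid moves},
each of which replaces one side of a cell by the other.
\end{itemize}
The {\em belt} is the infinite path through all $\gamma_u$,
with the factors of $\sigma_\pm$ taken in any order.

Let $G$ be the simply connected group of $\mathfrak{g}$, with maximal torus $H$,
opposite Borel subgroups $B_\pm=HN_\pm$, and Chevalley generators $e_i,f_i$.
Put
\begin{align*}
x_i^+(t)=\exp(te_i),\quad x_i^-(t)=\exp(tf_i),\quad
\bar s_i=x_i^+(1)x_i^-(-1)x_i^+(1).
\end{align*}
An assignment of elements of $G$ to the edges is {\em flat} if the two sides of
each cell have the same product.
Then the product along any route in the graph depends only on its ends.

\begin{definition}
A {\em positive system} is a function $t$ from the edges to $\mathbb{R}_{>0}$
such that $(\gamma,i)\mapsto x_i^+(t(\gamma,i))$ is flat.
Its {\em belt values} are the $t(\gamma_u,i)$ with $(i,u)\in P$.
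\end{definition}

For a reduced word of $w\in W$, the map
$(t_k)\mapsto x^+_{i_1}(t_1)\cdots x^+_{i_l}(t_l)$ is injective on
$\mathbb{R}_{>0}^l$, and its image $N^w_{>0}$ depends only on $w$
\cite[Proposition 2.7]{L2}.
So the values of a positive system on one side of a cell determine those on the
other side. In a square cell, opposite edges have equal values.

\begin{lemma}
\label{lem:exist}
(1) Any positive function on $P$ gives the belt values of a unique
positive system.
\par
(2) If $\gamma_v\le\gamma$ and $\gamma\sigma_i\le\gamma_m$, then $t(\gamma,i)$
depends only on the belt values with $v\le u<m$.
\end{lemma}

\begin{proof}
In (2) the edge lies on a path from $\gamma_v$ to $\gamma_m$, so (G2) applies.
Together with (G1), this also gives the uniqueness in (1).

For the existence we use a familiar shift construction (cf.\ \cite{De,GS,Pa}).
The product map $N^w_{>0}\times N^{w'}_{>0}\to N^{ww'}_{>0}$ is bijective
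when the lengths add.
Let $p=(p_m)_{m\in\Z}$ be a sequence in $N^{w_0}_{>0}$.
For $w\in W$, put $w_m=w_0^mww_0^m$ and factor
\begin{align*}
p_m=p'_mp''_m,\qquad p'_m\in N^{w_m}_{>0},\quad p''_m\in N^{w_m^{-1}w_0}_{>0}.
\end{align*}
Set $(p\cdot w)_m=p''_mp'_{m+1}$.
This defines a bijection on the set of such sequences, and
$(p\cdot w)\cdot w'=p\cdot(ww')$ when the lengths add.
Hence $\Br$ acts on the right.
Define $t(\gamma,i)$ so that $x_i^+(t(\gamma,i))$ is the initial
$s_i$-factor of $(p\cdot\gamma)_0$.
The product along a reduced word of $w$ starting at $\gamma$ is then the initial
$w$-factor of $(p\cdot\gamma)_0$, so $t$ is a positive system.
The product from $\Delta^m$ to $\Delta^{m+1}$ is $p_m$.
Therefore the belt values can be prescribed freely.
\end{proof}

\subsection{Y-seeds of paths}
\label{subsec:seeds}

In this subsection $\mathfrak{g}$ is simply laced,
and $i\sim j$ means $C_{ij}=-1$.
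In a hexagonal cell, the values on the sides $iji$ and $jij$ are related by
\begin{align}
\label{eq:hex}
(a,b,c)\mapsto\left(\frac{bc}{a+c},\ a+c,\ \frac{ab}{a+c}\right).
\end{align}
Thus the values of a positive system are subtraction-free rational functions of
its belt values.
Consequently, systems with values in any semifield make sense,
and Lemma \ref{lem:exist} holds for them.

Recall from \cite{FZ} the mutation of a {\em Y-seed} $(B,y)$ at $k$,
where $B$ is skew-symmetric.
With $[x]_+=\max(x,0)$ and $l,m\neq k$, it is given by
\begin{align}
\label{eq:ymut}
y'_k&=y_k^{-1},\qquad y'_l=y_l\,y_k^{[B_{kl}]_+}(1+y_k)^{-B_{kl}},\\
\label{eq:Bmut}
B'_{kl}&=-B_{kl},\qquad
B'_{lm}=B_{lm}+[\varepsilon B_{kl}]_+B_{km}+[\varepsilon B_{km}]_+B_{lk}.
\end{align}
The result does not depend on the sign $\varepsilon=\pm1$.
Formula \eqref{eq:Bmut} has the following meaning.
If $B$ is the Gram matrix of vectors $v_l$ for a skew-symmetric form,
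then $B'$ is the Gram matrix of
\begin{align}
\label{eq:vmut}
v'_k=-v_k,\qquad v'_l=v_l+[\varepsilon B_{kl}]_+v_k .
\end{align}

Let $\bw$ be a finite path whose edges have colors $i_1,\dots,i_L$
and values $t_1,\dots,t_L$.
An {\em interval} of $\bw$ is a pair $(k,k^+)$ of consecutive positions of
the same color. We denote it by $k$.
On the space with basis $\epsilon_1,\dots,\epsilon_L$ define
\begin{align*}
\omega(\epsilon_p,\epsilon_r)=\tfrac12 C_{i_pi_r}\,\mathrm{sgn}(p-r).
\end{align*}
The Y-seed of $\bw$ is indexed by the intervals, and it is given by
\begin{align*}
y_k=t_k/t_{k^+},\qquad B_{kl}=\omega(v_k,v_l),\qquad
v_k=\epsilon_k-\epsilon_{k^+}.
\end{align*}
The next lemma is well known (cf.\ \cite{FG}). We check it in our conventions.

\begin{lemma}
\label{lem:mut}
A braid move across a square only relabels the Y-seed.
A braid move across a hexagon mutates it at the interval contained in that hexagon.
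\end{lemma}

\begin{proof}
The first claim is clear.
Let the positions $p,p+1,p+2$ have colors $i,j,i$ and values $a,b,c$.
Let $k=(p,p+2)$, so that $y_k=a/c$.
The numbers $\omega(v_k,\epsilon_r)$ are $-1,1,-1$ for $r=p,p+1,p+2$,
and $0$ for other $r$.
Hence $B_{kl}=1$ if $l$ ends at $p$ or starts at $p+1$,
and $B_{kl}=-1$ if $l$ ends at $p+1$ or starts at $p+2$.
The other entries of row $k$ vanish.
By \eqref{eq:hex}, the move inverts $y_k$.
It multiplies $y_l$ by $y_k/(1+y_k)$ in the first two cases
and by $1+y_k$ in the last two.
This is \eqref{eq:ymut}.

Next, put
\begin{align*}
(\epsilon'_p,\epsilon'_{p+1},\epsilon'_{p+2})
=(\epsilon_{p+1},\ \epsilon_{p+2},\ \epsilon_p+\epsilon_{p+1}-\epsilon_{p+2}),
\end{align*}
and $\epsilon'_r=\epsilon_r$ otherwise. Then
$\omega(\epsilon'_p,\epsilon'_{p+1})=\omega(\epsilon'_{p+1},\epsilon'_{p+2})=\frac12$
and $\omega(\epsilon'_p,\epsilon'_{p+2})=-1$.
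These three vectors pair with the remaining ones as positions of colors $j,i,j$ do.
So in the new basis $\omega$ is the form of the new path.
The vectors of the new intervals are those of \eqref{eq:vmut} with $\varepsilon=1$.
\end{proof}

The intervals of the belt are indexed by $P$,
with $(i,u)$ joining the steps $u$ and $u+2$.
For $k=(i,u)$, the matrix $B$ of the belt satisfies
\begin{align}
\label{eq:Bbelt}
B_{kl}=1\quad\Longleftrightarrow\quad
l=(i,u-2),\ \mbox{ or }\ l=(j,u+1)\mbox{ with }j\sim i,
\end{align}
and it has no other positive entries.
Every left translate of the belt has the same matrix.

\subsection{Reformulation of Theorem \ref{thm:main}}

Let $\mathfrak{g}$ be of any finite type again.
For $0<\tau<1$, let $t_\tau$ be the positive system with belt values
\begin{align*}
t_\tau(\gamma_u,i)=\tau^{-\lfloor u/2\rfloor}.
\end{align*}
For $\beta\in\Br$ and $(i,u)\in P$, the coefficients of the
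belt translated by $\beta$ are
\begin{align*}
y^\beta_{i,u}(\tau)=\frac{t_\tau(\beta\gamma_u,i)}{t_\tau(\beta\gamma_{u+2},i)} .
\end{align*}
For $\beta=1$ they are all equal to $\tau$.
This is the specialization of \cite[Section 4.2]{N}.
We will deduce Theorem \ref{thm:main} from the following statement.

\begin{theorem}
\label{thm:coef}
Suppose that $y^\beta_k(\tau)=\tau$ for all $k\in P$ and $0<\tau<1$.
Then $\beta$ is a power of $\kappa$.
\end{theorem}

\begin{lemma}
\label{lem:fold}
It suffices to prove Theorem \ref{thm:coef} in simply laced type.
\end{lemma}

\begin{proof}
Types $B_n,C_n,F_4,G_2$ are obtained by folding $D_{n+1},A_{2n-1},E_6,D_4$.
Namely, $G$ is the fixed subgroup of a diagram automorphism $\vartheta$
of a simply laced group $\tilde G$.
The set $I$ is the set of $\vartheta$-orbits of nodes, the nodes in an orbit are
pairwise nonadjacent, and $x_i^+(t)=\prod_{j\in i}\tilde x_j^+(t)$.
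The homomorphism $\iota:\sigma_i\mapsto\prod_{j\in i}\tilde\sigma_j$
of braid groups is injective \cite{Cr,Mi}.
Lifting the bipartite decomposition, we get
$\iota(\gamma_u)=\tilde\gamma_u$ and $\iota(\kappa)=\tilde\kappa$.

By uniqueness, the system $\tilde t_\tau$ for $\tilde G$ is $\vartheta$-invariant.
So $\tilde t_\tau(\iota(\gamma),j)$ has the same value for all $j\in i$.
These values form a positive system for $G$, and it has the belt values of $t_\tau$.
Hence it is $t_\tau$.
Therefore, if $\beta$ satisfies the hypothesis of Theorem \ref{thm:coef},
so does $\iota(\beta)$.
Finally, $\iota(\beta)=\tilde\kappa^p$ implies $\beta=\kappa^p$.
\end{proof}

\section{Tropical Y-system}

Throughout this section $\mathfrak{g}$ is simply laced.
A {\em tropical system} is a system with values in the semifield $(\Z,\min,+)$.
For such a system the rule \eqref{eq:hex} becomes
\begin{align}
\label{eq:trop}
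(a,b,c)\mapsto(b+c-m,\ m,\ a+b-m),\qquad m=\min(a,c).
\end{align}
For any $J\subset I$, the function $1_J$, equal to $1$ on the edges with color
in $J$ and to $0$ on the others, is a tropical system.
For a tropical system $\rho$ and $k=(i,u)\in P$, set
\begin{align*}
\eta^\beta_k(\rho)=\rho(\beta\gamma_u,i)-\rho(\beta\gamma_{u+2},i),
\qquad \eta_k(\rho)=\eta^1_k(\rho).
\end{align*}

We say that a nonzero vector is {\em sign-coherent} if its entries are all
nonnegative or all nonpositive.
We use the following theorem \cite[Theorem 1.7]{DWZ}, \cite[Proposition 5.6]{FZ}:
for a skew-symmetric initial matrix, the tropical evaluation of every coefficient is
a Laurent monomial in the initial coefficients with sign-coherent exponent vector.
It gives the following counterpart of \cite[Lemma 3.1, Proposition 3.2]{N}.

\begin{proposition}
\label{prop:linear}
For each $\beta\in\Br$ there are finitely supported vectors
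$\bc_k=(c_{lk})_{l\in P}$ $(k\in P)$ of integers with the following properties.
\par
(i) Each $\bc_k$ is sign-coherent.
\par
(ii) If a tropical system $\rho$ has $\eta_l(\rho)\ge0$ for all $l\in P$, then
\begin{align*}
\eta^\beta_k(\rho)=\sum_{l\in P}c_{lk}\,\eta_l(\rho).
\end{align*}
\par
(iii) We have $\bc_k^{\mathrm T}B\,\bc_{k'}=B_{kk'}$ for the matrix $B$
in \eqref{eq:Bbelt}.
\end{proposition}

We first look at the smallest nontrivial case.

\begin{example}
Let $\mathfrak{g}$ be of type $A_2$ with $I_+=\{1\}$, and identify $P$ with $\Z$.
Take $\beta=\sigma_1$.
The translated belt is obtained by braid moves at the steps
$3m+1,3m+2,3m+3$ for all $m\in\Z$.
Its coefficients are
\begin{gather*}
y'_{3m}=y_{3m+1}^{-1},\qquad
y'_{3m+1}=y_{3m+3}(1+y_{3m+1})(1+y_{3m+4}),\\
y'_{3m+2}=\frac{y_{3m+1}\,y_{3m+2}\,y_{3m+4}}{(1+y_{3m+1})(1+y_{3m+4})}.
\end{gather*}
Their tropical evaluations are
$y_{3m+1}^{-1}$, $y_{3m+3}$, and $y_{3m+1}y_{3m+2}y_{3m+4}$.
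When all $y_l=\tau$, their orders at $\tau=0$ are $-1$, $1$, and $3$.
The order $1$ occurs only for the monomial which is a single variable.
By (i), this is so for every braid:
a monomial such as $y_1y_2y_3^{-1}$ never appears.
\end{example}

\begin{proof}[Proof of Proposition \ref{prop:linear}]
Fix $k,k'\in P$.
By (G1), for large $m$ there is a path $\bw'$ from $\gamma_{-m}$ to $\gamma_m$
which contains a segment of the translated belt covering the intervals $k$ and $k'$.
Let $\bw$ be the part of the belt with the same ends.
By (G2) and Lemma \ref{lem:mut}, the Y-seed of $\bw'$ is obtained from that of $\bw$
by finitely many mutations.
Let $\bc_k$ be the exponent vector of the tropical evaluation of the
coefficient of $\bw'$ at $k$. Then (i) holds.

We prove (ii) and (iii) for all the seeds of the sequence, by induction.
The initial exponent vectors are the unit vectors.
Consider a mutation at $r$, and let $\varepsilon$ be the sign of the current
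vector $\bc_r$.
By \eqref{eq:ymut}, the vectors change according to \eqref{eq:vmut} with
this $\varepsilon$.
So their Gram matrix for the initial form remains equal to the current
exchange matrix, which gives (iii).
Let $\eta'_l$ be the current tropical coefficients of $\rho$.
By the induction hypothesis, $\varepsilon\eta'_r\ge0$.
So the mutation replaces $\eta'_r$ by $-\eta'_r$ and, for $l\neq r$,
it replaces $\eta'_l$ by
\begin{align*}
\eta'_l+[B'_{rl}]_+\eta'_r-B'_{rl}\min(0,\eta'_r)
=\eta'_l+[\varepsilon B'_{rl}]_+\eta'_r,
\end{align*}
where $B'$ is the current matrix.
This is the same linear rule, which gives (ii).

Finally, the numbers $\eta_l(\rho)$ can be prescribed freely by
Lemma \ref{lem:exist}.
So (ii) determines $\bc_k$, and it does not depend on the choices made.
\end{proof}

We also need one tropical system with trivial stabilizer.
Let $\rho_0$ be the one whose belt values are $1$ for $u<0$ and $0$ for $u\ge0$.
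The argument below is a tropical form of the Garside-theoretic
arguments in \cite{Kr,BT}.

\begin{proposition}
\label{prop:free}
If $\rho_0(\beta\gamma,i)=\rho_0(\gamma,i)$ for all edges, then $\beta=1$.
\end{proposition}

\begin{proof}
The rule \eqref{eq:trop} preserves nonnegativity, so $\rho_0\ge0$.
Comparing $\rho_0$ with $1_\emptyset$ and $1_I$ by Lemma \ref{lem:exist} (2), we get
\begin{align}
\label{eq:rho0}
\rho_0(\gamma,i)=0\quad(\gamma\in\Br^+),\qquad \rho_0(\sigma_i^{-1},i)=1 .
\end{align}

We claim that if $\gamma\in\Br^+$ and $\rho_0(\gamma\sigma_i^{-1},i)=0$,
then $\gamma\sigma_i^{-1}\in\Br^+$.
We use induction on the length of $\gamma$.
For $\gamma=1$ the assumption never holds, by \eqref{eq:rho0}.
Otherwise write $\gamma=\gamma'\sigma_j$ with $\gamma'\in\Br^+$.
We may assume $j\neq i$.
Consider the cell of colors $i,j$ whose two sides end at $\gamma$.
The last edges of both sides have value $0$.
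Then all edges of the cell have value $0$.
This is clear for a square.
For a hexagon, $c=0$ in \eqref{eq:trop} gives $m=0$, and then $a+b=0$.
Now descend from $\gamma'$ along its side of the cell.
By the induction hypothesis, we stay in $\Br^+$.
So the initial vertex of the cell lies in $\Br^+$,
and hence so does $\gamma\sigma_i^{-1}$. The claim follows.

Let $\beta$ be as in the statement.
Then $\rho_0$ vanishes on every path starting at $\beta$.
Take such a path ending at $\gamma_m$ with $m>0$ large, and descend along it.
The claim gives $\beta\in\Br^+$.
The same applies to $\beta^{-1}$, so $\beta=1$.
\end{proof}

\section{Proof of Theorem \ref{thm:main}}

There are two steps.
We first show that a braid fixing the constant characters keeps all the
coefficients equal to $\tau$.
We then prove Theorem \ref{thm:coef} by letting $\tau\to0$.

\subsection{Constancy of the coefficients}

In this subsection $\mathfrak{g}$ is of any finite type.
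The following lemma is a form of the description in \cite{DKP,Bo}.

\begin{lemma}
\label{lem:flat}
Let $\chi$ be a character of $\bar\cA$, and put
$z(\gamma,i)=\chi(T_\gamma(\bar E_i))$.
Then the assignment $(\gamma,i)\mapsto x_i^-(z(\gamma,i))\,\bar s_i$ is flat.
\end{lemma}

\begin{proof}
For a reduced word $(i_1,\dots,i_\nu)$ of $w_0$, put
$\bar E_{[k]}=T_{i_1}\cdots T_{i_{k-1}}(\bar E_{i_k})$ and
$F_{[k]}=T_{i_1}\cdots T_{i_{k-1}}(F_{i_k})$.
By \cite[8.30]{Ja}, the product
\begin{align*}
\Theta^{[\nu]}\cdots\Theta^{[1]},\qquad
\Theta^{[k]}=\sum_{r\ge0}(-1)^rq_{i_k}^{-r(r-1)/2}
\frac{F_{[k]}^r}{[r]_{q_{i_k}}!}\otimes\bar E_{[k]}^r,
\end{align*}
is the quasi-$R$-matrix. In particular, it does not depend on the word.
Its homogeneous components lie in $U^-_R\otimes_R\cA$,
where $U^-_R$ is the $R$-algebra generated by the $F_i$.
This tensor product embeds in $U_q(\mathfrak{g})^{\otimes2}$,
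since both factors are torsion free over the discrete valuation ring $R$.

Specialize the first factor at $q=1$, and apply $\chi$ to the second.
On Lusztig's integral form, $T_i$ specializes to $\mathrm{Ad}\,\bar s_i$ \cite{L1}.
So $F_{[k]}$ becomes
$f_{[k]}=\mathrm{Ad}(\bar s_{i_1}\cdots\bar s_{i_{k-1}})f_{i_k}$,
and $\Theta^{[k]}$ becomes $\exp(-z_kf_{[k]})$ with $z_k=\chi(\bar E_{[k]})$.
Taking the inverse, we see that
\begin{align*}
\exp(z_1f_{[1]})\cdots\exp(z_\nu f_{[\nu]})\,\bar s_{i_1}\cdots\bar s_{i_\nu}
=x^-_{i_1}(z_1)\bar s_{i_1}\cdots x^-_{i_\nu}(z_\nu)\bar s_{i_\nu}
\end{align*}
does not depend on the word.
Choose two words which begin with the two sides of a braid relation
and agree afterwards.
Their later factors are equal and cancel.
This proves flatness on the cells starting at $1$.
For the cells starting at $\gamma$, replace $\chi$ by $\chi\circ T_\gamma$.
\end{proof}

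Put $\bar\kappa=\prod_{i\in I_+}\bar s_i\prod_{i\in I_-}\bar s_i$ and
\begin{align*}
M(\xi)=\prod_{i\in I_+}x_i^-(\xi_i)\bar s_i\prod_{i\in I_-}x_i^-(\xi_i)\bar s_i .
\end{align*}
These elements form Steinberg's cross-section.
Every element of $N_-\bar\kappa N_-$ is conjugate under $N_-$ to some $M(\xi)$
\cite[8.9]{St}, \cite{HL}.
A Coxeter element fixes no nonzero vector, so the endomorphism
$s\mapsto s^{-1}\bar\kappa s\bar\kappa^{-1}$ of $H$ is surjective.
It follows that
\begin{align}
\label{eq:St}
\mbox{every element of $B_-\bar\kappa B_-$ is conjugate under $B_-$
to some $M(\xi)$.}
\end{align}

\begin{proposition}
\label{prop:const}
If $\chi_\xi\circ T_\beta=\chi_\xi$ for all $\xi\in\C^I$, then
$y^\beta_k(\tau)=\tau$ for all $k\in P$ and $0<\tau<1$.
\end{proposition}

\begin{proof}
Fix $\tau$ and write $t=t_\tau$.
Define $n:\Br\to N_+$ by $n(1)=1$ and
$n(\gamma\sigma_i)=n(\gamma)x_i^+(t(\gamma,i))$.
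Consider the flags $\cF(\gamma)=n(\gamma)B_-\in G/B_-$.

1) {\em The monodromy.}
Choose $d\in H$ with $\alpha_i(d)=\tau^{-1}$ for all $i$.
Conjugation by $d$ shows that $\tau^{-1}t$ is a positive system.
It has the same belt values as $(\gamma,i)\mapsto t(\kappa\gamma,i)$,
so the two coincide. Therefore
\begin{align*}
n(\kappa\gamma)=n(\kappa)\,d\,n(\gamma)\,d^{-1},\qquad
\cF(\kappa\gamma)=b\,\cF(\gamma),\qquad b:=n(\kappa)d\in B_+ .
\end{align*}
No root takes the value $1$ on $d^h$.
Hence $b^h$ is conjugate to $d^h$ under $N_+$.
Since $G$ is simply connected, the centralizer of $d^h$ is $H$.
So the centralizer of $b^h$ is contained in $B_+$.

2) {\em The constant character.}
We have $x_i^+(a)\in B_-\bar s_iB_-$ for $a\neq0$, so $b\in B_-\bar\kappa B_-$.
By \eqref{eq:St}, $b=g_0M(\xi)g_0^{-1}$ for some $g_0\in B_-$ and $\xi\in\C^I$.
Let $z$ be the function attached to $\chi_\xi$ in Lemma \ref{lem:flat}.
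Define $g:\Br\to G$ by
\begin{align*}
g(1)=g_0,\qquad g(\gamma\sigma_i)=g(\gamma)\,x_i^-(z(\gamma,i))\,\bar s_i .
\end{align*}
Then $g(\kappa)=g_0M(\xi)=bg_0$.
Since $\chi_\xi\circ T_\kappa=\chi_\xi$, we have $z(\kappa\gamma,i)=z(\gamma,i)$,
and therefore $g(\kappa\gamma)=b\,g(\gamma)$ for all $\gamma$.

We claim that $g(\gamma)B_-=\cF(\gamma)$ for all $\gamma$.
For $\gamma=\kappa^m$ both sides are $b^mB_-$.
In both families, the flags at the ends of an edge of color $i$ are in relative
position $s_i$.
Hence, along a path whose word is reduced in $W$, the two end flags
determine the intermediate ones.
So the families agree along the belt, and the agreement persists under braid moves.
The claim follows from (G1) and (G2).

3) {\em The braid $\beta$.}
By assumption $z(\beta\gamma,i)=z(\gamma,i)$.
So $g(\beta\gamma)=b'g(\gamma)$ for all $\gamma$, where $b'=g(\beta)g_0^{-1}$.
Since $\beta$ commutes with $\kappa^h=\Delta^2$, the element $b'$ commutes with $b^h$.
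By 1), we can write $b'=n's$ with $n'\in N_+$ and $s\in H$.
By 2), $\cF(\beta\gamma)=b'\cF(\gamma)$.
Since $N_+\cap B_-=\{1\}$, this means
\begin{align*}
n(\beta\gamma)=n'\,s\,n(\gamma)\,s^{-1}.
\end{align*}
Thus $t(\beta\gamma,i)=\alpha_i(s)\,t(\gamma,i)$.
The factor $\alpha_i(s)$ cancels in the ratio $y^\beta_{i,u}(\tau)$.
\end{proof}

\subsection{The $0/\infty$ limit}

We now prove Theorem \ref{thm:coef}.
By Lemma \ref{lem:fold} we may assume that $\mathfrak{g}$ is simply laced.
Let $\bc_k$ be the vectors of Proposition \ref{prop:linear} for $\beta$.

1) {\em The vectors $\bc_k$ are unit vectors.}
The values of $t_\tau$ are subtraction-free rational functions of $\tau$.
Their orders at $\tau=0$ form a tropical system with $\eta_l=1$ for all $l$.
By Proposition \ref{prop:linear} (ii), the order of $y^\beta_k(\tau)$ is
$\sum_lc_{lk}$.
By hypothesis this order is $1$.
Since $\bc_k$ is sign-coherent, it is the unit vector at some $\pi(k)\in P$.
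Thus
\begin{align}
\label{eq:pi}
\eta^\beta_k(\rho)=\eta_{\pi(k)}(\rho)
\quad\mbox{whenever all $\eta_l(\rho)\ge0$}.
\end{align}

2) {\em The map $\pi$ preserves colors.}
For $l=(j,v)\in P$, let $\rho$ be the tropical system whose belt value is $1$
at $(j,u)$ for $u\le v$, and $0$ elsewhere.
Then $\eta_{l'}(\rho)=\delta_{ll'}$.
Compare $\rho$ with $1_{\{j\}}$ and $1_\emptyset$ by Lemma \ref{lem:exist} (2).
We find that $\rho(\beta\gamma_u,i)$ is $\delta_{ij}$ for $u\ll0$ and $0$ for $u\gg0$.
Summing \eqref{eq:pi} over all $k$ of color $i$, we obtain
\begin{align*}
\#\{k\mid \mbox{$k$ has color $i$ and $\pi(k)=l$}\}=\delta_{ij}.
\end{align*}
So $\pi$ is a bijection which preserves colors.

3) {\em The map $\pi$ is a shift.}
Write $\pi(i,u)=(i,u+2p(i,u))$.
By Proposition \ref{prop:linear} (iii), $B_{\pi(k)\pi(k')}=B_{kk'}$.
By \eqref{eq:Bbelt}, for each $k$ there is at most one $k'$ of a given color
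with $B_{kk'}=1$, and this relation is invariant under $u\mapsto u+2$.
Hence $B_{kk'}=1$ implies $p(k)=p(k')$.
The quiver of $B$ is connected, so $p$ is a constant.

4) {\em Conclusion.}
Apply \eqref{eq:pi} to $\rho_0$, whose coefficients $\eta_l$ are $0$ or $1$.
For each $i$, the two sequences $\rho_0(\beta\gamma_u,i)$ and
$\rho_0(\gamma_{u+2p},i)$, indexed by $(i,u)\in P$,
have the same successive differences.
Both vanish for $u\gg0$, so they are equal.
Put $\beta'=\beta\kappa^{-p}$, so that $\beta'\gamma_{u+2p}=\beta\gamma_u$.
Then the system $(\gamma,i)\mapsto\rho_0(\beta'\gamma,i)$ has the belt values
of $\rho_0$, and so it is $\rho_0$.
Proposition \ref{prop:free} gives $\beta'=1$, that is, $\beta=\kappa^p$.

Theorem \ref{thm:coef} is proved.
Combined with Proposition \ref{prop:const}, it yields Theorem \ref{thm:main}.

\end{document}
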